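\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\Schur}{\mathsf{S}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\tomega}{\tilde{\omega}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\rep}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
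\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cch}{c}

\begin{document}

\title[The unstable symplectic character of the Torelli group]
{Graph complexes and the unstable symplectic character of the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lower central series of the Torelli group of genus $g$ gives a graded Lie
algebra of symplectic representations. Garoufalidis and Getzler found a formula
for its character under a Koszulity hypothesis, and both the hypothesis and the
formula are now known in weights at most $g/3$. For $g\ge5$ we prove the formula
in weights at most $4g-5$. In the same range, weight $2$ excepted, the Johnson
homomorphism of a surface with one boundary component is injective. We show that
Koszulity holds in weights at most $(g+1)/2$ and fails in weight $g$, which
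answers a question of Kupers and Randal-Williams. We also show that in each genus
the formula fails in infinitely many weights.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

Let $\Gamma_g$ be the mapping class group of a closed oriented surface $\Sigma_g$
of genus $g\ge3$, and put $H=H_1(\Sigma_g,\Q)$. The action on integral homology
defines the Torelli group $\mathrm{T}_g$ through the exact sequence
\[
1\longrightarrow \mathrm{T}_g\longrightarrow\Gamma_g\longrightarrow\Sp(2g,\Z)
\longrightarrow1 .
\]
The rationalized quotients of the lower central series of $\mathrm{T}_g$ form a
graded Lie algebra $\ft_g=\bigoplus_{n\ge1}\ft_g(n)$, and we call $n$ the
\emph{weight}. Each $\ft_g(n)$ is a finite sum of irreducible representations
$\rep{\mu}$ of $\Sp(H)$, where $\mu$ is a partition with at most $g$ parts.
Garoufalidis and Getzler \cite[Theorem 1.3]{GG} computed the character
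$\cch_t(\ft_g)=\sum_n[\ft_g(n)]t^n$ in the limit $g\to\infty$, under a Koszulity
hypothesis. We keep $g$ fixed and study two problems:
\begin{itemize}
\item[(P1)] find the weights in which their formula gives the character of $\ft_g$;
\item[(P2)] find the weights in which their hypothesis holds.
\end{itemize}
We will see that the formula remains true well after the hypothesis has failed.

\subsection{The Torelli Lie algebras}

Let $\ft_g^1$ and $\ft_{g,1}$ be the analogues of $\ft_g$ for a surface with one
marked point and with one boundary component. Let $\fu_g$, $\fu_g^1$, $\fu_{g,1}$
be the graded Lie algebras of the prounipotent radicals of the corresponding
relative completions. We call these six the \emph{Torelli Lie algebras}. By Hain
\cite{Hain} (see \cite[Lemma 3.2]{KRW}) there are equivariant extensions
\begin{equation}\label{eq.ext}
\Q(2)\to\ft\to\fu,\qquad \Q(2)\to\ft_{g,1}\to\ft_g^1,\qquad
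\fp_g\to\ft_g^1\to\ft_g .
\end{equation}
The first holds for each of the three surfaces. Here $\Q(2)$ is a central trivial
representation of weight $2$, and $\fp_g$ is the free Lie algebra on $H$ modulo
the symplectic bivector.

Let $\fh$ be the Lie algebra of derivations of positive weight of the free Lie
algebra on $H$ which kill the symplectic bivector. The \emph{Johnson
homomorphism} $\ft_{g,1}\to\fh$ factors through a map $\tau:\fu_{g,1}\to\fh$.
Hain's presentation \cite[Theorem 8.2]{HainJ} (see also \cite[\S1]{NW}) says that
for $g\ge4$,
\begin{equation}\label{eq.hain}
\fu_{g,1}=\mathbb{L}(\fh(1))\big/\bigl(\ker(\Wedge^2\fh(1)\to\fh(2))\bigr),
\qquad \fh(1)=\Wedge^3H,
\end{equation}
where $\mathbb{L}$ denotes the free Lie algebra.

Write $H_k(\fg)_n$ for the weight $n$ part of the Chevalley--Eilenberg homology
of $\fg$. We say that $\fg$ is \emph{Koszul in weights $\le W$} if $H_k(\fg)_n=0$
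whenever $k\ne n$ and $n\le W$.

\subsection{The stable range}

Kupers and Randal-Williams \cite{KRW} proved that the Torelli Lie algebras are
Koszul in weights $\le g/3$. For $\fu_g$ this was proved independently by Felder,
Naef and Willwacher \cite{FNW}, using graph complexes. The formula of \cite{GG}
follows in weights $\le g/3$. Morita asked whether the Johnson homomorphism is
injective outside weight $2$. Naef and Willwacher \cite[Theorem 1]{NW}, improving
on \cite[Theorem B]{KRW}, proved this in weights $\le g/3$.

In the other direction, \cite[Remark 3.5]{KRW} shows that $\ft_g$ is not Koszul
for $g\ge4$, without locating an off-diagonal class. That argument uses the
central $\Q(2)$, and \cite[Question 3.6]{KRW} asks whether $\fu_g$ can be Koszul.

\subsection{Statement of the results}

Let $\Lambda$ be the ring of symmetric functions, with complete functions $h_d$
and power sums $p_d$. Let $\Exp$ and $\Log$ be the plethystic exponential and
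logarithm, with $p_d\circ t=t^d$, and let $\tomega$ be the involution
$p_d\mapsto-p_d$. Following \cite{GG}, put
\[
\bv=\sum_{\substack{j,d\ge0,\ 2j-2+d\ge1\\ (j,d)\ne(1,1)}}t^{2j-2+d}h_d,
\qquad
\DD'=\sum_{d\ge1}\Bigl(\frac d2\frac{\partial^2}{\partial p_d^2}
+\frac{\partial}{\partial p_{2d}}\Bigr),
\]
\[
\ba=\tomega\exp(-\DD')\Exp(\bv),\qquad
\ba^1=\tomega\exp(-\DD')\Exp(th_1+\bv).
\]
The signs are such that $\ba=1-t\rep{1^3}+\cdots$. We specialize from $\Lambda$
to the representation ring $R(\Sp(H))$ by the map of $\lambda$-rings
$p_1\mapsto H$.

\begin{theorem}\label{thm.char}
For $g\ge5$, the following congruences hold in $R(\Sp(H))[[t]]$:
\[
\cch_t(\ft_g)\equiv t^2-\Log\ba,\qquad
\cch_t(\ft_{g,1})\equiv t^2-\Log\ba^1\pmod{t^{4g-4}} .
\]
\end{theorem}

\begin{theorem}\label{thm.johnson}
For $g\ge5$, the map $\tau:\fu_{g,1}\to\fh$ is injective in weights $\le4g-5$.
Thus $\ft_{g,1}(n)\to\fh(n)$ is injective for $n\le4g-5$, $n\ne2$.
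\end{theorem}

\begin{theorem}\label{thm.koszul}
Let $g\ge4$ and let $\fg$ be any of the six Torelli Lie algebras.
\begin{itemize}
\item[(a)] $\fg$ is Koszul in weights $\le(g+1)/2$.
\item[(b)] $H_{g-1}(\fg)_g$ contains $\rep{g,g,1^{g-2}}$. In particular, $\fu_g$
is not Koszul.
\end{itemize}
\end{theorem}

Some bound on the weight is necessary in Theorem \ref{thm.char}.

\begin{theorem}\label{thm.fail}
For every $g\ge3$, the two sides of each congruence in Theorem \ref{thm.char}
differ in infinitely many weights.
\end{theorem}

\begin{remark}
We do not know whether $4g-5$ is optimal in Theorem \ref{thm.char}, or whether
$\tau$ is injective in all weights. Nor do we determine the first weight in which
Koszulity fails; it lies between $(g+2)/2$ and $g$.
\end{remark}

As in \cite{FNW}, we compare $\fu_{g,1}$ with a dg Lie algebra of graphs. Instead
of stable invariant theory, we use Howe duality and Kostant's theorem, which hold
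in every genus. This homological form of the modification rules of Koike and
Terada \cite{KT} goes back to Enright and Willenbring \cite{EW} and to Sam,
Snowden and Weyman \cite{SSW}. The new point is that the partitions carried by
graphs have restricted shapes. Because of this, the unstable homology stays out
of degrees $\le2$ until weight $4g-4$, and only those degrees matter for the
comparison.

\section{Symmetric functions and Howe duality}

\subsection{The two generating series}

We use the notation of \cite{Macdonald}. In particular, $\kappa'$ is the
conjugate of a partition $\kappa$, $\ell(\kappa)$ is its length, and
$\omega s_\kappa=s_{\kappa'}$. The adjoint of multiplication by $p_d$ for the
Hall inner product is $d\,\partial/\partial p_d$. Hence $\exp(-\DD')$ is adjoint
to multiplication by $\Exp(-h_2)$.

\begin{lemma}\label{lem.series}
$\ba^1=(1-t^2)(1-tp_1+t^2)\,\ba$.
\end{lemma}

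\begin{proof}
Put $\partial=\partial/\partial p_1$. Since $\partial h_d=h_{d-1}$,
\[
1+t^2+tp_1+t\,\partial\bv=\sum_{j,d\ge0}t^{2j+d}h_d=\frac{\Exp(th_1)}{1-t^2}.
\]
Therefore $\Exp(th_1+\bv)=(1-t^2)\bigl(1+t^2+t(p_1+\partial)\bigr)\Exp(\bv)$.
Now use the operator identity $\exp(-\DD')(p_1+\partial)=p_1\exp(-\DD')$ and
apply $\tomega$.
\end{proof}

\subsection{A dual pair}

Fix a symplectic basis $\alpha_c,\beta_c$ of $H$. Let $E$ be a vector space with
basis $x_1,\dots,x_r$. When working in weights $\le n$ we take $r\ge3n$. The
abelian Lie algebra $\fn=\Sym^2E$ acts on $K=\Wedge(H\otimes E)$, with $xy$
acting as multiplication by
\[
\Omega_{xy}=\sum_{c=1}^g\bigl((\alpha_c\otimes x)\wedge(\beta_c\otimes y)
+(\alpha_c\otimes y)\wedge(\beta_c\otimes x)\bigr).
\]
This extends to an action of
$\mathfrak{sp}_{2r}=\fn^*\oplus\mathfrak{gl}(E)\oplus\fn$, in which the natural
action of $\mathfrak{gl}(E)$ is shifted by $-g$ times the trace. All
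$\GL(E)$-weights below refer to the natural action. Skew Howe duality
\cite[\S3.8]{Howe} gives
\[
K=\bigoplus_\mu\rep{\mu}\otimes K_\mu,\qquad \ell(\mu)\le g,\quad\mu_1\le r,
\]
where $K_\mu$ is an irreducible $\mathfrak{sp}_{2r}$-module whose part of lowest
degree is the Schur module $\Schur_\nu E$. Here and below $\nu=\mu'$, so that
$\nu_1\le g$.

Put $y_a=g+a-\nu_a$ for $1\le a\le r$. This sequence is strictly increasing, and
$y_a\ge a$. Given $J\subset\{1,\dots,r\}$, change the sign of $y_a$ for each
$a\in J$ and sort the result as $y_1^J<\dots<y_r^J$. Define
\[
\nu^J_a=g+a-y^J_a,\qquad \|J\|=\sum_{a\in J}a .
\]
These signed permutations are the minimal coset representatives for the Levi
subalgebra $\mathfrak{gl}(E)$, and $\|J\|$ is their length. Kostant's theorem
\cite{Kostant} therefore reads
\begin{equation}\label{eq.kostant}
H_i(\fn;K_\mu)=\bigoplus_{\|J\|=i}\Schur_{\nu^J}E .
\end{equation}
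If $J$ has largest element $j$, then $y_1^J=-y_j$ and $y_j^J<y_j$. So
$\kappa=\nu^J$ satisfies
\begin{equation}\label{eq.kappa}
\kappa\supset\nu,\qquad|\kappa|=|\nu|+2\sum_{a\in J}y_a,\qquad
\kappa_1=g+1+y_j,\qquad\ell(\kappa)\ge j .
\end{equation}

\subsection{The functors $\RR^i$}

By a \emph{module} we mean a finite-dimensional polynomial representation $M$ of
$\GL(E)$, of degree at most $r$, with an equivariant action of $\fn$. Write
$\ch M\in\Lambda$ for its character and $M_\kappa$ for its space of highest
weight vectors of weight $\kappa$. Define representations of $\Sp(H)$ by
\[
\RR^i(M)=H^i\bigl(\fn;\Hom(K,M)\bigr)^{\GL(E)} .
\]
A short exact sequence of modules gives a long exact sequence of these groups.
Let $D$ denote the action of $x_1^2\in\fn$. It preserves highest weight vectors.

\begin{proposition}\label{prop.R}
Let $M$ be a module.
\begin{itemize}
\item[(a)] $\sum_i(-1)^i[\RR^i(M)]$ is the specialization of
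$\omega\exp(-\DD')\ch M$.
\item[(b)] The multiplicity of $\rep\mu$ in $\RR^i(M)$ is at most
$\sum_{\|J\|=i}\dim M_{\nu^J}$. These two numbers have the same alternating sum
over $i$.
\item[(c)] Put $m=g+1-\nu_1$ and $\kappa=(g+1+m,\nu_2,\nu_3,\dots)$. If
$D^m:M_\nu\to M_\kappa$ is onto, then $\rep\mu$ does not occur in $\RR^1(M)$.
\end{itemize}
\end{proposition}

\begin{proof}
The cochains are $\Hom_{\GL(E)}(\Wedge^i\fn\otimes K,M)$. We have
$K=\bigoplus_\lambda\Schur_\lambda H\otimes\Schur_{\lambda'}E$ and
$\sum_i(-1)^i\ch\Wedge^i\fn=\Exp(-h_2)$, which gives (a). For (b), filter $M$ by
polynomial degree. Then $\fn$ acts trivially on the graded pieces, and
\eqref{eq.kostant} computes the first page of the spectral sequence.

For (c), let $\Delta(\nu)=\Sym(\fn)\otimes\Schur_\nu E$ be the parabolic Verma
module, and let $e_\nu\in\Schur_\nu E$ be a highest weight vector. By the
standard presentation of a finite-dimensional irreducible module, the kernel $Z$
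of $\Delta(\nu)\to K_\mu$ is generated by the singular vector $D^me_\nu$. So $Z$
is a quotient of $\Delta(\kappa)$. Since $\Delta(\nu)$ is free over $\Sym(\fn)$,
the multiplicity space of $\rep\mu$ in $\RR^1(M)$ is the cokernel of the first
map in
\[
M_\nu=\Hom(\Delta(\nu),M)\longrightarrow\Hom(Z,M)\subset
\Hom(\Delta(\kappa),M)=M_\kappa .
\]
Here homomorphisms commute with $\fn$ and $\GL(E)$, and the composite is $D^m$.
\end{proof}

\section{Graph cohomology in genus $g$}

Let $L$ be the dg Lie algebra $\mathsf{GC}_{(g),1}$ of \cite{FNW,NW}, in the case
of surfaces. It is spanned by connected graphs without tadpoles whose vertices
are decorated by elements of $H$. Every vertex has valence at least $3$,
decorations included. Edges and decorations are odd, and vertices are even.

The differential is the sum of two operations. \emph{Splitting} replaces a vertex
by two vertices joined by an edge. \emph{Gluing} removes two decorations at
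different vertices, multiplies by their intersection number, and joins the two
vertices by an edge. The bracket glues two graphs in the same way. A graph with
$i$ edges and vertices of valences $d_1,\dots,d_N$ has weight $n=\sum_a(d_a-2)$
and cohomological degree $1-n+i$.

To avoid confusion with Lie algebra homology, we write $\mathcal H^j(L)$ for the
cohomology of the complex $L$. We use two known facts, valid for every $g$.
\begin{itemize}
\item[(G1)] $\mathcal H^j(L)=0$ for $j<0$ \cite[Theorem 3(i)]{FNW}.
\item[(G2)] Projection to trees gives an injective map of Lie algebras
$\mathcal H^0(L)\to\fh$, which is bijective in weight $1$ \cite[\S3.1]{NW}.
\end{itemize}

For $d\ge3$, define a module
\[
T_d=\Sym^dE\oplus\Sym^{d-2}E\oplus\Sym^{d-4}E\oplus\cdots .
\]
Here $\fn$ acts by multiplication, and products of degree greater than $d$ are
zero. Give $T_d$ weight $d-2$, and let
\[
\CO=\Sym(T_3\oplus T_4\oplus T_5\oplus\cdots),
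\]
with $\fn$ acting by derivations. The weight $n$ part $\CO(n)$ has polynomial
degree at most $3n$, and all its degrees are congruent to $n$ modulo $2$.
Moreover,
\begin{equation}\label{eq.chO}
\sum_nt^n\ch\CO(n)=\Exp(th_1+\bv).
\end{equation}

\begin{proposition}\label{prop.ss}
For each $n$ there is a finite spectral sequence of representations of $\Sp(H)$
which starts from the groups $\RR^i(\CO(n))$ and converges to $H_{n-i}(L)_n$.
\end{proposition}

\begin{proof}
The Chevalley--Eilenberg complex of $L$ is spanned by possibly disconnected
graphs. A graph of weight $n$ with $i$ edges has homological degree $n-i$. Filter
by the number $N$ of vertices. The associated graded differential is gluing,
within a component or between two components.

Abbreviate $\Omega_{ab}\in\Wedge^2(H\otimes\Q^N)$ for the element attached to the
$a$th and $b$th basis vectors $\epsilon_a,\epsilon_b$. For
$\mathbf d=(d_1,\dots,d_N)$, let $\mathcal K(\mathbf d)$ be the part of
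multidegree $\mathbf d$ of the Koszul complex
\[
\Wedge(H\otimes\Q^N)\otimes\Wedge(\psi_{ab}:a<b),\qquad
\psi_{ab}\mapsto\Omega_{ab}.
\]
The variable $\psi_{ab}$ represents an edge and has multidegree
$\epsilon_a+\epsilon_b$. The dual of the graded piece with $N$ vertices is
$\bigl(\bigoplus_{\mathbf d}\mathcal K(\mathbf d)\bigr)^{\mathbb S_N}$, where
$d_a\ge3$ and $\sum_a(d_a-2)=n$.

On the other hand, $\CO(n)$ is the sum over $N$ of
$\bigl(\bigoplus_{\mathbf d}T_{d_1}\otimes\dots\otimes T_{d_N}\bigr)^{\mathbb S_N}$.
Let $F$ be a polynomial functor of degree at most $r$. By Cauchy's formula,
$\Hom_{\GL(E)}(F(E),\bigotimes_a\Sym^{e_a}E)$ is dual to the part of multidegree
$(e_1,\dots,e_N)$ of $F(\Q^N)$. Apply this to $F(E)=\Wedge^i\fn\otimes K$, and
record the summand $\Sym^{e_a}E$ of $T_{d_a}$ by $z_a^{(d_a-e_a)/2}$, where $z_a$
has multidegree $2\epsilon_a$. We find that the complex computing
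$\RR^\bullet(\bigotimes_aT_{d_a})$ is dual to the part of multidegree $\mathbf d$
of
\[
\Wedge(H\otimes\Q^N)\otimes\Q[z_1,\dots,z_N]\otimes\Wedge(\psi_{ab}:a\le b),
\qquad\psi_{ab}\mapsto\Omega_{ab}-\delta_{ab}z_a .
\]
The two terms of the differential come from the actions of $\fn$ on $K$ and on
the $T_{d_a}$. The elements $z_a-\Omega_{aa}$ are polynomial generators over
$\Wedge(H\otimes\Q^N)$. Hence $\psi_{aa}\mapsto0$, $z_a\mapsto\Omega_{aa}$
defines a quasi-isomorphism onto $\mathcal K(\mathbf d)$. It commutes with
permutations of the vertices.
\end{proof}

\section{A vanishing theorem}

Note that $H_k(L)_n=0$ for $k>n$, whereas $k$ may be zero or negative.

\begin{theorem}\label{thm.vanish}
We have $H_k(L)_n=0$ in each of the following cases:
\begin{itemize}
\item[(a)] $k=n-1$ and $2n\le g+1$;
\item[(b)] $k\le n-2$ and $n+2k<2g$;
\item[(c)] $g\ge5$, $k\le2$, $k<n$ and $n+2k<4g$.
\end{itemize}
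In each case $\RR^{n-k}(\CO(n))$ is already zero.
\end{theorem}

We need two lemmas. Let $\CO'\subset\CO$ be the subalgebra obtained by replacing
$T_4$ with its submodule $\Sym^4E\oplus\Sym^2E$. It will be used in Section
\ref{sec.koszul}.

\begin{lemma}\label{lem.slice}
If $2n\le g+1$, then $\RR^1(\CO(n))=\RR^1(\CO'(n))=0$.
\end{lemma}

\begin{proof}
The argument is the same for $\CO$ and $\CO'$. Both are polynomial rings on
monomial generators, and $D$ is a locally nilpotent derivation. The generators
$u=x_1^3$ and $v=x_1$ of $T_3$ are highest weight vectors, with $Dv=u$ and
$Du=0$. Any generator of weight $w$ other than $u$ has degree at most $2w$ in
$x_1$. Consequently, an element of weight $n$ and of degree at least $2n+e$ in
$x_1$ is divisible by $u^e$.

Take $m$ and $\kappa$ as in Proposition \ref{prop.R}(c), and let
$f\in\CO(n)_\kappa$. The element $s=v/u$ satisfies $Ds=1$, so we can integrate
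with respect to it in the usual way. Put
\[
F=\int_0^s\frac{\sigma^{m-1}}{(m-1)!}\,e^{-\sigma D}f\,d\sigma
=\sum_{p\ge0}\frac{(-1)^p\,s^{m+p}D^pf}{(m-1)!\,p!\,(m+p)}\in\CO[u^{-1}].
\]
Integration by parts gives $D^mF=f$. The degree of $D^pf$ in $x_1$ is
$g+1+m+2p\ge2n+m+p$, so $u^{m+p}$ divides $D^pf$. Thus $F$ is a polynomial. It
has weight $n$, and it is a highest weight vector of $\GL(E)$-weight $\nu$.
Proposition \ref{prop.R}(c) applies.
\end{proof}

\begin{lemma}\label{lem.shape}
If $\Schur_\kappa E$ occurs in $\CO(n)$ and $1\le p\le\ell(\kappa)$, then
\[
\sum_{a=1}^p(\kappa_a-1)+2\ell(\kappa)\le3n+\binom{p+1}2 .
\]
\end{lemma}

\begin{proof}
Evaluate the polynomial functor $\CO(n)$ on the superspace $E\oplus\Q\xi$, where
$\xi$ is odd. By \cite{BR},
$\Schur_\kappa(E\oplus\Q\xi)=\bigoplus_\rho\Schur_\rho E\otimes\xi^{|\kappa/\rho|}$,
the sum being over vertical strips $\kappa/\rho$. Remove one box from every row
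of $\kappa$. This shows that there is a nonzero product of generators, of weight
$n$, which has degree $\ell(\kappa)$ in $\xi$ and degree $\kappa_a-1$ in $x_a$
for $a\le\ell(\kappa)$.

Give $\xi$ height $2$, give $x_1,\dots,x_p$ height $1$, and give the other $x_a$
height $0$. The height of our product is the left-hand side of the inequality. A
generator contains $\xi$ at most once. If its weight is $w\ge2$, its height is
therefore at most $w+3\le3w$. A generator of weight $1$ has height at most $3$,
except for the $\binom{p+1}2$ generators $x_ax_b\xi$ with $a\le b\le p$, which
have height $4$. These are odd, so each occurs at most once in the product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.vanish}]
Put $i=n-k$. By Proposition \ref{prop.ss} it suffices to show that
$\RR^i(\CO(n))=0$. Lemma \ref{lem.slice} gives (a). It also gives (c) when $i=1$,
since then $2n\le6\le g+1$.

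Suppose that $i\ge2$ and $\RR^i(\CO(n))\ne0$. By Proposition \ref{prop.R}(b),
some $\kappa=\nu^J$ with $\|J\|=i$ occurs in $\CO(n)$. Let $j=\max J\ge2$, and
put
\[
B=|\kappa|-2i=\sum_{a\in J}(2g-\nu_a)+\sum_{a\notin J}\nu_a .
\]
The second expression comes from \eqref{eq.kappa}. Since $|\kappa|\le3n$,
\begin{equation}\label{eq.B}
B\le n+2k=i+3k .
\end{equation}
Each element of $J$ contributes at least $g$ to $B$. An element of $J$ together
with a smaller index outside $J$ contributes at least $2g$, because $\nu$ is
decreasing. It follows that $B\ge2g$, which proves (b).

For (c), assume that $g\ge5$ and $k\le2$, so that $B\le i+6$. By \eqref{eq.B} it
is enough to prove that $B\ge4g$. This is clear if $J$ has at least four
elements. There are four other cases.

\emph{Case 1: $J$ has three elements.} If $J=\{1,2,3\}$, then $3g\le B\le12$,
which is impossible. Otherwise some index smaller than $j$ lies outside $J$, and
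$B\ge g+g+2g$.

\emph{Case 2: $J=\{j_0,j\}$ with $2\le j_0<j$.} If $j=3$, then $3g\le B\le11$,
which is impossible. If $j\ge4$, pair $j_0$ with $1$, and pair $j$ with another
smaller index outside $J$. This gives $B\ge4g$.

\emph{Case 3: $J=\{1,j\}$.} We show that this cannot occur. Here $i=j+1$ and
\[
3g+(j-3)\nu_j\le B\le j+7 .
\]
For $j=2$ this gives $2g\le9$. For $j\ge3$ and $\nu_j\ge1$ it gives $3g\le10$. So
$\nu_j=0$. Then $\kappa_1=2g+1+j$, $\kappa_2=g+2+y_1\ge g+3$ and
$\ell(\kappa)\ge j$. Lemma \ref{lem.shape} with $p=2$ gives
\[
3g+3j+2\le3n+3\le3j+12,
\]
and again $3g\le10$.

\emph{Case 4: $J=\{j\}$.} This cannot occur either. Here $i=j$ and
$\kappa_1=2g+1+j-\nu_j$. Lemma \ref{lem.shape} with $p=1$ gives
\[
2g+3j-\nu_j\le3n+1\le3j+7,
\]
so $\nu_j\ge2g-7\ge3$. Then $B\ge2g+(j-2)\nu_j\ge3j+4>j+6$, a contradiction.
\end{proof}

\section{The symplectic character of the Torelli Lie algebra}

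In this section we deduce Theorems \ref{thm.char} and \ref{thm.johnson} from the
vanishing theorem and the following general lemma.

\begin{lemma}\label{lem.compare}
Let $G$ be a dg Lie algebra graded by positive weights, finite-dimensional in
each weight, with $\mathcal H^j(G)=0$ for $j<0$. Suppose that $H_k(G)_n=0$
whenever $k\le2$ and $k<n\le W$. Put $\fg=\mathcal H^0(G)$. Then, in weights
$\le W$, we have $\mathcal H^\bullet(G)=\fg$, $H_\bullet(G)=H_\bullet(\fg)$, and
\[
\fg=\mathbb L(\fg(1))\big/\bigl(\ker(\Wedge^2\fg(1)\to\fg(2))\bigr).
\]
\end{lemma}

\begin{proof}
Let $n\le W$, and assume inductively that $\mathcal H^\bullet(G)=\fg$ in weights
less than $n$. Filter the Chevalley--Eilenberg complex by word length. In weight
$n$, the first page consists of $\mathcal H^j(G)(n)$ in degree $1-j$, of length
one, and of $(\Wedge^p\fg)(n)$ in degree $p$, of length $p\ge2$. The
differentials lower the length, and lower the degree by one. Hence the terms with
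$j\ge1$ neither support nor receive a differential. For these $j$ we get
$\mathcal H^j(G)(n)=H_{1-j}(G)_n=0$.

The first page is now the Chevalley--Eilenberg complex of $\fg$, so
$H_\bullet(G)_n=H_\bullet(\fg)_n$. The last assertion follows because $H_1(\fg)$
and $H_2(\fg)$ are the spaces of minimal generators and relations of $\fg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.johnson}]
If $k\le2$ and $n\le4g-5$, then $n+2k<4g$. By (G1) and Theorem
\ref{thm.vanish}(c), Lemma \ref{lem.compare} applies to $L$ with $W=4g-5$. By
(G2), the resulting presentation of $\mathcal H^0(L)$ is Hain's presentation
\eqref{eq.hain}. Thus
\begin{equation}\label{eq.compare}
\fu_{g,1}\cong\mathcal H^\bullet(L),\qquad H_\bullet(\fu_{g,1})\cong H_\bullet(L)
\qquad\text{in weights}\le4g-5 .
\end{equation}
The composite $\fu_{g,1}\to\mathcal H^0(L)\to\fh$ agrees with $\tau$ on
generators, and hence equals $\tau$. Its second map is injective by (G2).
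\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.char}]
On symmetric functions of degree congruent to $n$ modulo $2$ we have
$(-1)^n\omega=\tomega$. Propositions \ref{prop.R}(a) and \ref{prop.ss} and
equation \eqref{eq.chO} therefore show that $\sum_{k,n}(-1)^k[H_k(L)_n]t^n$ is
the specialization of $\ba^1$. The same Euler characteristic for $\fu_{g,1}$ is
$\Exp(-\cch_t(\fu_{g,1}))$. By \eqref{eq.compare},
\[
\cch_t(\fu_{g,1})\equiv-\Log\ba^1\pmod{t^{4g-4}} .
\]
The first extension in \eqref{eq.ext} gives the formula for $\ft_{g,1}$.

By Labute \cite{Labute}, $\Exp(-\cch_t(\fp_g))=1-t[H]+t^2$. The other two
extensions then give
\[
\cch_t(\ft_{g,1})-\cch_t(\ft_g)=-\Log\bigl((1-t^2)(1-t[H]+t^2)\bigr),
\]
and Lemma \ref{lem.series} gives the formula for $\ft_g$.
\end{proof}

\begin{remark}
By \eqref{eq.compare}, $\mathcal H^\bullet(L)$ is concentrated in degree zero in
weights $\le4g-5$. This was known in weights $\le g-2$
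\cite[Theorem 3(iii)]{FNW}. It also follows that, in weights $\le4g-5$, the image
of $\tau$ is the common kernel of the higher Enomoto--Satoh traces of \cite{NW},
since that kernel is $\mathcal H^0(L)$.
\end{remark}

\section{Proof of Theorem \ref{thm.koszul}}\label{sec.koszul}

\subsection{Koszulity in weights at most $(g+1)/2$}

For $g=4$ the assertion only says that $\fg$ has no generators of weight $2$. Let
$g\ge5$ and $2n\le g+1$. If $k\le n-2$, then $n+2k<3n<2g$. So parts (a) and (b)
of Theorem \ref{thm.vanish} give $\RR^i(\CO(n))=0$ for all $i>0$. By
\eqref{eq.compare}, $\fu_{g,1}$ is Koszul in these weights. Moreover,
$\RR^0(\CO(n))$ is the associated graded of $H_n(L)_n$.

We pass to $\ft_{g,1}$. The constant term $T_4\to\Q$ is a map of modules. It
extends to a derivation of $\CO$ which kills the other $T_d$, and we get an exact
sequence
\[
0\longrightarrow\CO'(n)\longrightarrow\CO(n)\longrightarrow\CO(n-2)
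\longrightarrow0 .
\]
By Lemma \ref{lem.slice}, the map $\RR^0(\CO(n))\to\RR^0(\CO(n-2))$ is onto.

In the proof of Proposition \ref{prop.ss}, the constant term of $T_4$ corresponds
to $z_a^2$, and hence to $\Omega_{aa}^2$. So on graphs the derivation deletes an
isolated four-valent vertex and pairs its decorations with $\Omega_{aa}^2$. This
is the cap product with an invariant $2$-cochain $\theta$ of weight $2$, which is
closed because there are no $3$-cochains of that weight. We conclude that
\begin{equation}\label{eq.cap}
\theta\,\cap:H_n(\fu_{g,1})_n\longrightarrow H_{n-2}(\fu_{g,1})_{n-2}
\end{equation}
is onto. Taking $n=2$ shows that $[\theta]\ne0$.

The part of $\CO(2)$ of polynomial degree zero is a line. By Proposition
\ref{prop.R}(b), $[\theta]$ therefore spans the invariants of
$H^2(\fu_{g,1})_2$. The class of the extension $\ft_{g,1}\to\fu_{g,1}$ is
invariant. It is nonzero because $\ft_{g,1}$ is generated in weight $1$. So it is
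a nonzero multiple of $[\theta]$. In the Gysin sequence
\[
H_{k+1}(\fu_{g,1})_n\to H_{k-1}(\fu_{g,1})_{n-2}\to H_k(\ft_{g,1})_n\to
H_k(\fu_{g,1})_n
\]
with $k\ne n$, the last group is zero. The second is zero unless $k=n-1$, and in
that case the first map is onto by \eqref{eq.cap}. Thus $\ft_{g,1}$ is Koszul in
weights $\le(g+1)/2$. By \cite[Proposition 3.4]{KRW}, Koszulity of $\ft_{g,1}$ in
weights $\le W$ implies the same for the other five Lie algebras. This proves (a).

\subsection{A class in weight $g$}

Grade the representations of $\Sp(H)$ by the one-parameter subgroup for which
$\alpha_1$ has \emph{level} $1$, $\beta_1$ has level $-1$, and the other basis
vectors have level $0$. In $L$ and in the Torelli Lie algebras, the level is at
most the weight. For a graded representation $M$ with this property, let
$M^\sharp$ be the part where level and weight are equal.

The functor $\sharp$ is exact and commutes with tensor products. Hence it
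commutes with Lie algebra homology and with presentations. On a summand $\rep\mu$
of weight $n$ it vanishes if $\mu_1<n$. If $\mu_1=n$, it gives the irreducible
representation $\rep{\mu_2,\mu_3,\dots}$ of $\Sp(2g-2)$, which determines $\mu$.

Suppose that $\mu_1=n\le g$ and that $\kappa=\nu^J$ occurs in $\CO(n)$, with
$J\ne\emptyset$. Since $\ell(\kappa)\ge\ell(\nu)=n$, Lemma \ref{lem.shape} gives
$\kappa_1\le n+2$. But $\kappa_1\ge g+1+\max J$ by \eqref{eq.kappa}. So $n=g$ and
$J=\{1\}$. It follows that
\begin{equation}\label{eq.sharp}
H_k(L^\sharp)_n=0\qquad\text{for }k<n\le g,\quad(k,n)\ne(g-1,g).
\end{equation}
As $g-1\ge3$, Lemma \ref{lem.compare} applies to $L^\sharp$ with $W=g$. Together
with (G2) and \eqref{eq.hain}, it gives
$H_\bullet(\fu_{g,1}^\sharp)=H_\bullet(L^\sharp)$ in weights $\le g$.

Now take $\mu=(g,g,1^{g-2})$. Then $\nu=(g,2^{g-1})$ and
$\nu^{\{1\}}=(g+2,2^{g-1})$. We claim that the second of these occurs in $\CO(g)$
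and the first does not.

A product of $N$ symmetric powers contains only partitions with at most $N$ rows.
Since $\nu$ has $g$ rows and $3g-2$ boxes, it could occur only in
$\Sym^{g-1}(\Sym^3E)\otimes E$. Pieri's rule excludes this, because removing one
box from $\nu$ leaves $g$ rows. On the other hand,
\[
\bigwedge_{a=3}^{g+2}(x_1\wedge x_2\wedge x_a)\in\Wedge^g(\Wedge^3E)
\]
is a highest weight vector of weight $(g,g,1^g)$. Applying $\omega$, we see that
the conjugate partition $(g+2,2^{g-1})$ occurs in $\Sym^g(\Sym^3E)\subset\CO(g)$.
This proves the claim.

By Propositions \ref{prop.R}(b) and \ref{prop.ss}, $\rep\mu$ occurs in
$H_{g-1}(L)_g$. Hence it occurs in $H_{g-1}(\fu_{g,1})_g$. Since $\sharp$ kills
$\Q(2)$, the same holds for $\ft_{g,1}$, $\ft_g^1$ and $\fu_g^1$.

Finally, $\ft_g^\sharp=\fu_g^\sharp$ is the quotient of $\fu_{g,1}^\sharp$ by
$\fp_g^\sharp=\Q\alpha_1$, which lies in weight $1$. An equivariant projection
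onto this line is a map of Lie algebras, so
$\fu_{g,1}^\sharp\cong\Q\alpha_1\times\fu_g^\sharp$. Therefore
\[
H_k(\fu_{g,1}^\sharp)_n=H_k(\fu_g^\sharp)_n\oplus H_{k-1}(\fu_g^\sharp)_{n-1}.
\]
With $(k,n)=(g-2,g-1)$, this and \eqref{eq.sharp} give
$H_{g-2}(\fu_g^\sharp)_{g-1}=0$. With $(k,n)=(g-1,g)$ it then gives
$H_{g-1}(\fu_g^\sharp)_g=H_{g-1}(\fu_{g,1}^\sharp)_g$. This proves (b). \qed

\section{Proof of Theorem \ref{thm.fail}}

The Lie algebras $\ft_g$ and $\ft_{g,1}$ are finitely generated, so their Hilbert
series converge near $t=0$. Let $\delta(t)$ be obtained from $-\Log\ba^1$ by
taking dimensions in genus $g$, that is, by setting every $p_d$ equal to $2g$. By
Lemma \ref{lem.series}, it suffices to show that $\delta(t)$ has radius of
convergence zero. We do this by isolating a Bernoulli term, as Borinsky
\cite{Borinsky} does for undecorated graphs.

Let $z_q$ be the generating function of the equivariant top weight Euler
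characteristics of the moduli spaces of pointed curves of genus $q$. The formula
following Theorem 2 of \cite{NW} says that, for $n\ge2$ and large genus, the
character of $\fu_{g,1}(n)$ is the coefficient of $t^n$ in
\[
-\sum_{q\ge0}t^{2q-2}\,z_q\big|_{p_d\mapsto-t^dp_d} .
\]
An element of $\Lambda$ is determined by its specializations in large genus. So
this series agrees with $-\Log\ba^1$ in weights $\ge2$. Write $P_d=1+p_d$, which
is to be replaced by $1-2gt^d$.

We use the formulas of Chan, Faber, Galatius and Payne \cite[\S1]{CFGP}. In this
section $\mu$ and $\phi$ denote the M\"obius and Euler functions. First,
\[
z_0=-P_1\sum_{d\ge1}\frac{\mu(d)}d\log P_d+\frac{P_1^2-P_2}2,\qquad
z_1=-\sum_{d\ge1}\frac{\phi(d)}{2d}\log P_d-\frac{P_1^2}{4P_2}+P_1-\frac34 .
\]
These contribute convergent series. For $q\ge2$,
\[
z_q=\sum\frac{(-1)^{k-r}(k-1)!\,B_r\,m^{r-1}}{r!\,P_m^k}
\prod_{p\mid(m,d_1,\dots,d_s)}(1-p^{-r})
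\prod_{i=1}^s\frac{\mu(m/d_i)^{a_i}P_{d_i}^{a_i}}{a_i!},
\]
where $B_r$ is a Bernoulli number and $p$ runs over primes. The sum is over
$k,m\ge1$, $r,s\ge0$, proper divisors $d_1<\dots<d_s$ of $m$, and positive
integers $a_i$, subject to
\[
\textstyle\sum a_i+r=k+1,\qquad\sum a_id_i+q-1=km .
\]
As noted in \cite{CFGP}, these conditions force $k\le q$ and $m\le2q+2$.

Call a series $\sum c_nt^n$ \emph{small} if $|c_n|\le C^{n+1}(n!)^{1/4}$ for some
$C$. Convergent series are small. Smallness is preserved by sums, and by
substituting for $t$ a convergent series without constant term.

Consider the terms with $m\ge2$. From $d_i\le m/2$ we get $(k+r-1)m\le2q-2$.
Since $r\le k+1$, this gives $r\le(q+1)/2$. It also gives $(k+1)m\le7q$, and so
$m^{k+1}\le2^{7q}$. For fixed $k,m,r$, the multinomial theorem bounds the sum of
the numbers $(k-1)!/(r!\prod a_i!)$ by $m^{k+1}$. As $|B_r|\le r!$, the absolute
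values of the coefficients of all these terms sum to at most
$C^q\lceil q/2\rceil!$ for an absolute constant $C$.

Each term has at most $2q+1$ factors $P_d^{\pm1}$. After substitution, their
product is dominated coefficientwise by $(1-2gt)^{-2q-1}$. Only $q\le n/2+1$
contributes to $t^n$. Hence the total contribution to $\delta(t)$ of the terms
with $m\ge2$ is small.

For $m=1$ there is one term, with $k=q-1$ and $r=q$. These terms contribute
\[
\sum_{q\ge2}\frac{B_q}{q(q-1)}\,\sigma^{2q-2},\qquad\sigma=t(1-2gt)^{-1/2}.
\]
For even $q$ we have $|B_q|\ge q!/(2\pi)^q$, so this series is not small in
$\sigma$. Since $t$ is a convergent series in $\sigma$, it is not small in $t$
either. Thus $\delta(t)$ is not small, and in particular it diverges. \qed

\section{Computations}

The coefficients of $t^2-\Log\ba$ are tabulated in \cite{GG} as combinations of
the symplectic Schur functions
$s_{\rep\lambda}=\omega\exp(-\DD')s_{\lambda'}$. That computation reaches weight
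$13$, where the results of \cite{KRW,FNW} require $g\ge39$. By Theorem
\ref{thm.char}, it determines $\ft_g(n)$ for $n\le13$ and every $g\ge5$.

To read the tables in genus $g$, apply Proposition \ref{prop.R} to
$\Schur_{\lambda'}E$ with the trivial action of $\fn$. This recovers the
modification rule: $s_{\rep\lambda}$ specializes to $(-1)^{\|J\|}\rep\mu$ if
$\lambda'=(\mu')^J$, and to zero if there is no such pair $(\mu,J)$. For example,
$s_{\rep{3,1^6}}$ becomes $-\rep{3,1^4}$ in genus $5$. So it is not enough to
discard the partitions with more than $g$ parts.

The following table is derived from those of \cite{GG}. It lists all cases with
$g\ge5$, $n\le8$ and $\ell(\mu)\le g$ in which the multiplicity of $\rep\mu$
differs from its stable value.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
$g$&$n$&$\rep\mu$&stable multiplicity&multiplicity in $\ft_g(n)$\\ \hline
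$5$&$7$&$\rep{3,1^4}$&$4$&$3$\\
$5$&$8$&$\rep{2,1^4}$&$16$&$14$\\
$5$&$8$&$\rep{3,1^3}$&$32$&$31$\\
$5$&$8$&$\rep{2^3,1^2}$&$9$&$8$\\
$5$&$8$&$\rep{3,2,1^3}$&$20$&$18$\\
$6$&$8$&$\rep{3,1^5}$&$8$&$7$\\ \hline
\end{tabular}
\end{center}

\end{document}
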